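\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\begin{center}
\large\bf Birationally rigid weighted Fano hypersurfaces\\
with terminal quotient singularities
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
We show that a quasi-smooth terminal Fano hypersurface of index 1 in a weighted projective space is birationally superrigid whenever its degree is at least 40 times the largest weight. The equation need not be general, and the singularities may be non-isolated and of arbitrarily large index. The proof combines a bound for the degrees of generators of multiplier ideals with multiplicity estimates on weighted blow ups and a weighted hypertangent divisor.

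Bibliography: 19 titles.
\end{quote}

\noindent 14E05, 14E08, 14J45

\section*{Introduction}

{\bf 0.1. Statement of the main result.} In dimension three, all quasi-smooth terminal weighted Fano hypersurfaces of index 1 are birationally rigid \cite{CPR,CP}. The corresponding question in higher dimensions is open. We answer it for all hypersurfaces whose weights are small compared with the degree.

Let $\PP=\PP(a_1,\dots,a_N)$ be a complex weighted projective space and put $\alpha=\max a_l$. Consider a hypersurface $X=\{f=0\}\subset\PP$ of degree $d$, where
$$
a_1+\dots+a_N=d+1 .
$$
We always assume that $d\geqslant 6\alpha$, so that $N\geqslant7$, and that:
\begin{itemize}
\item $X$ is {\it quasi-smooth}: the partial derivatives of $f$ have no common zero except the origin;
\item $X$ is {\it well formed}: any $N-1$ of the weights have no common factor, and $X\cap\Sing\PP$ has codimension at least 2 in $X$.
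\end{itemize}
Then $X$ has cyclic quotient singularities and $K_X=-H$, where $H$ is the class of ${\cal O}_X(1)$; see \cite{IF}. By Grothendieck's theorem \cite{CL}, $\operatorname{Cl}X=\mathbb ZH$.

\medskip
{\bf Theorem 0.1.} {\it If $X$ has terminal singularities and $d\geqslant40\alpha$, then $X$ is birationally superrigid.}

\medskip
{\bf Corollary 0.1.} {\it Under these assumptions, every birational map from $X$ to a Mori fibre space is an isomorphism. In particular, $X$ is non-rational and $\operatorname{Bir}X=\operatorname{Aut}X$.}

\medskip
The theorem concerns dimensions 39 and higher. We do not settle the case $d<40\alpha$. The constant 40 is unlikely to be optimal, but Example 0.2 shows that it cannot be replaced by 3.

\medskip
{\bf 0.2. Examples.} By the Reid--Tai criterion \cite{Reid}, $X$ is terminal if and only if every non-trivial element of every local stabilizer has age greater than 1.

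\medskip
{\bf Example 0.1.} Suppose that all the weights divide $d$ and at least two of them equal 1. Quasi-smooth members exist (take the Fermat polynomial), and all of them are well formed and terminal. Indeed, if $e^{2\pi i\theta}$ with $0<\theta<1$ has a fixed point on the punctured cone over $X$, then $\theta d\in\mathbb Z$. Its age $\sum\{\theta a_l\}$ is congruent to $\theta$ modulo 1 and is at least $2\theta$, so it exceeds 1.

For instance, put $e_1=\dots=e_{39}=40$, $e_{40}=41$, and $e_{j+1}=e_j(e_j-1)+1$ for $j\geqslant40$. For $n\geqslant40$ and $d=e_n(e_n-1)$, Theorem 0.1 applies to every quasi-smooth hypersurface
$$
X_d\subset\PP(1,1,d/e_1,\dots,d/e_n).
$$
Here $(-K_X)^n=40^{38}d^{2-n}$ and $d>40^{2^{n-39}}$. So these superrigid $n$-folds have doubly exponentially small anticanonical degree.

\medskip
{\bf Example 0.2.} A general hypersurface of degree $3a$ in $\PP(1^{a+1},a,a)$, $a\geqslant3$, is terminal by the same computation. Its equation can be written as $y^2x+yf_{2a}+f_{3a}=0$, where $x,y$ have weight $a$ and $f_{2a},f_{3a}$ do not involve $y$. The birational involution $y\mapsto-y-f_{2a}/x$ is not biregular, so this variety is not superrigid.

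\medskip
{\bf 0.3. Maximal singularities.} Let $\Sigma\subset|mH|$ be a mobile linear system and $E$ a prime divisor over $X$. Write $A=A(E)$ for the log discrepancy of $E$ and put
$$
\eta=\tfrac1m\ord_E\Sigma .
$$
The divisor $E$ is a {\it maximal singularity} of $\Sigma$ if $\eta>A-1$. A terminal $X$ is {\it birationally superrigid} if no mobile system has a maximal singularity. By the Noether--Fano inequality this is equivalent to the first claim of Corollary 0.1; see \cite[Theorem 1.26]{CS}.

The first step towards Theorem 0.1 is the following estimate, which does not require terminality.

\medskip
{\bf Theorem 0.2.} {\it For every mobile system $\Sigma$ and every prime divisor $E$ over $X$,}
$$
2\eta\leqslant\frac{d-2\alpha}{d-5\alpha}\,A .
$$

{\bf 0.4. The structure of the proof.} Section 1 proves Theorem 0.2. For $d\geqslant40\alpha$ it forces a maximal singularity to satisfy $A<35/16$. On a smooth variety this would leave only centres of codimension 2. Over terminal quotient singularities, however, there can be many divisors of such small discrepancy, and we have no list of them.

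In Section 2 we show that each of these divisors is obtained from a weighted blow up by at most one further blow up. We also prove a numerical lemma: if the first two terms in the weighted expansion of $f$ are both degenerate, then the discrepancy of the weighted blow up is almost 1 or larger. Section 3 uses this lemma to exclude all the remaining divisors.

\medskip
{\bf 0.5. Historical remarks.} Superrigidity of smooth hypersurfaces of index 1 was proved by Iskovskikh and Manin for quartic threefolds \cite{IM}, by Pukhlikov for general hypersurfaces \cite{P98}, and by de Fernex for all of them \cite{dF}. Zhuang \cite{Zh} found a short proof in large dimension, which also covers complete intersections.

For the 95 families of weighted threefold hypersurfaces, rigidity is due to Corti, Pukhlikov and Reid for general members \cite{CPR} and to Cheltsov and Park for all quasi-smooth members \cite{CP}; see the survey \cite{DGO}. These proofs go through the list of families. They also use Kawamata's theorem that a terminal threefold quotient point has a unique divisorial extraction. No such theorem is available in higher dimensions, and in dimension four the list already has more than eleven thousand entries \cite{BK}. The higher-dimensional results with quotient singularities that we know of treat special series, such as certain hypersurfaces of degree $2a+1$ in $\PP(1^{a+2},a)$ \cite{CSZ}, or prove non-rationality of very general members \cite{Ok}.

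Several ingredients below come from earlier work. Proposition 1.1 is reduced to Pukhlikov's multiplicity estimate \cite{P02}. Bounding the threshold of a pair by the threshold of its multiplier ideal is Zhuang's idea \cite[Theorem 1.6]{Zh}; we replace his count of colengths by a bound for the degrees of generators. The passage from local cohomology to such a bound is known from weighted regularity \cite{Sym,BE}. The divisor used in Subsection 3.1 is a weighted version of the hypertangent divisors of \cite{P98}, and the ring built from it is an unprojection of the kind used in \cite{CPR}.

\section{Mobile systems on the affine cone}

This section contains the proof of Theorem 0.2. We transfer valuations to the cone over $X$ (Subsection 1.1), bound multiplicities (Subsection 1.2) and the degrees of generators of multiplier ideals (Subsection 1.3), and combine the two bounds (Subsection 1.4).

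\medskip
{\bf 1.1. Valuations on the cone.} Put
$$
S=\C[x_1,\dots,x_N],\qquad R=S/(f),\qquad C=\operatorname{Spec}R\subset\A^N .
$$
The punctured cone $C^\circ=C\setminus\{0\}$ is non-singular. We identify $\Sigma$ with a subspace of $R_m$.

For $g\in R_k$, let $v(g)$ be the coefficient of $E$ in the pull back of the $\mathbb Q$-Cartier divisor $\{g=0\}$. Taking the minimum over homogeneous components, we get a valuation $v$ of $R$. Its centre is a homogeneous subvariety of $C$ different from $\{0\}$.

Fix a homogeneous rational function $h$ of degree 1 on $C$. The form $\Omega=\operatorname{Res}(dx_1\wedge\dots\wedge dx_N/f)$ generates the canonical sheaf of $C^\circ$ and has degree 1. Hence $\Omega=h\,\zeta\wedge dh/h$ for a rational top form $\zeta$ on $X$. Since $\C^*$ acts freely in codimension 1, we have $\operatorname{div}\zeta=-\operatorname{div}h$, and so
\begin{equation}\label{A}
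A=\ord_E\zeta+1+v(h).
\end{equation}
The right hand side is also the log discrepancy of $v$ over $C$. Let $\theta\in[0,1)$ be the fractional part of $v(h)$. Then $A\equiv\theta$, and $v(g)\equiv k\theta$ for non-zero $g\in R_k$, modulo $\mathbb Z$.

\medskip
{\bf 1.2. Multiplicities.} In the next statement the weights are arbitrary.

\medskip
{\bf Proposition 1.1.} {\it Let $\A^r$, $r\geqslant7$, be graded by positive integer weights, and let $V\subset\A^r$ be an irreducible homogeneous hypersurface. Let $k\in\{1,2\}$, and let $Z$ be a cycle of codimension $k$ on $V$ cut out by $k$ homogeneous polynomials of degree $m$. If $T\subset V$ is an irreducible homogeneous subvariety of dimension $k+1$ and $V$ is non-singular along $T\setminus\{0\}$, then $\mult_TZ\leqslant m^k$.}

\medskip
{\bf Proof.} For the standard grading this is \cite[Proposition 5]{P02}, where the hypersurface is only required to be non-singular along the given subvariety.

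In general, let $\psi\colon\A^r\to\A^r$ be given by general forms whose ordinary degrees are the given weights. This map is finite and flat. For $z\neq0$ the evaluation $\psi\mapsto\psi(z)$ is a linear surjection. By generic smoothness, $\psi^{-1}(V)$ is therefore non-singular over the non-singular points of $V\setminus\{0\}$, and $\psi$ is \'etale over a prescribed point of $T\setminus\{0\}$.

A component $T'$ of $\psi^{-1}(T)$ maps onto $T$, so $\mult_{T'}\psi^*Z=\mult_TZ$. The cycle $\psi^*Z$ is cut out by forms of ordinary degree $m$, and the standard case applies. Q.E.D.

\medskip
{\bf 1.3. Generators of multiplier ideals.} We refer to \cite[Chapter 9]{Laz} for multiplier ideals. Let $(V,\iota)$ be either $(C,1)$ or $(\A^N,d+1)$. Let $\mathfrak b\subset{\cal O}(V)$ be a non-zero ideal generated by homogeneous elements of one degree $m$, and let $c>0$ be rational. Denote by ${\cal J}\subset{\cal O}(V)$ the homogeneous ideal of functions which, outside the origin, belong to the multiplier ideal of $\mathfrak b^c$. Put $Q={\cal O}(V)/{\cal J}$.

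\medskip
{\bf Lemma 1.1.} {\it If $\dim Q\leqslant2$, then $\Tor^S_j(Q,\C)$ vanishes in all degrees greater than $\lfloor cm\rfloor-\iota+(j+2)\alpha$.}

\medskip
{\bf Proof.} Put $k_0=\lfloor cm\rfloor-\iota$. We first observe that
$$
H^i(V\setminus\{0\},{\cal J})_k=0\qquad\text{for }i>0,\ k>k_0 .
$$
This is Nadel vanishing on the orbifold $(V\setminus\{0\})/\C^*$, whose canonical class is $-\iota H$. Explicitly, let $\pi$ be a log resolution of the quotient variety and of the linear system $\mathfrak b$, with source $X'$ and fixed part $\Phi$. The group in question is
$$
H^i\bigl(X',K_{X'}+\lceil(k+\iota)\pi^*H-c\Phi\rceil\bigr),
$$
and it vanishes by the Kawamata--Viehweg theorem.

Let $\mathfrak m$ be the ideal of the origin. We have $H^0_{\mathfrak m}(Q)=0$ by the definition of ${\cal J}$. Since ${\cal O}(V)$ has depth at least 4, we have $H^i_{\mathfrak m}(Q)\cong H^i(V\setminus\{0\},{\cal J})$ for $i=1,2$. The higher local cohomology is zero. Thus all local cohomology of $Q$ lies in degrees at most $k_0$.

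The Koszul complex of $x_1,\dots,x_N$ gives a spectral sequence from the modules $\Tor^S_{j+i}(H^i_{\mathfrak m}(Q),\C)$, $i\leqslant2$, to $\Tor^S_j(Q,\C)$. It also shows that these modules lie in degrees at most $k_0+(j+i)\alpha$. Q.E.D.

\medskip
{\bf 1.4. Proof of Theorem 0.2.} Let $\mathfrak a\subset R$ be the ideal generated by $\Sigma$. Two general elements of $\Sigma$ cut out a cycle $Z$ of codimension 2 on $C$. By Proposition 1.1, $\mult_pZ\leqslant m^2$ outside a closed homogeneous subset of dimension at most 2.

At a point $p$ outside this subset, restrict $\mathfrak a$ to a general non-singular surface germ. The inequality $\operatorname{lct}^2\cdot\,e\geqslant4$ between the threshold and the Samuel multiplicity of an ideal on a surface \cite[Theorem 0.1]{dFEM}, together with inversion of adjunction, gives $\operatorname{lct}_p\mathfrak a\geqslant2/m$.

Fix a rational number $c\in(1,2)$ and let ${\cal J}\subset R$ be the ideal of Subsection 1.3 for $\mathfrak a^{c/m}$. We have just shown that
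\begin{equation}\label{dim}
\dim R/{\cal J}\leqslant2 .
\end{equation}
By the definition of a multiplier ideal,
\begin{equation}\label{vJ}
v({\cal J})>c\eta-A .
\end{equation}
Let $J\subset S$ be the preimage of ${\cal J}$. Lemma 1.1 with $j=1$ shows that $J$ is generated by homogeneous elements $q_j$ of degrees $k_j\leqslant3\alpha$.

Put $\lambda=(d-2\alpha)/(3\alpha)$. We claim that the multiplier ideal of $J^\lambda$ is trivial on $\A^N\setminus\{0\}$. Take $r$ divisible by all the weights. The ideal $\mathfrak b$ generated by the spaces $q_j^rS_{r(3\alpha-k_j)}$ is generated in the single degree $3\alpha r$. Outside the origin it has the same integral closure as $J^r$. Apply Lemma 1.1 to $\mathfrak b^{\lambda/r}$ with $j=0$. The corresponding quotient ring of $S$ has no generators in degrees greater than
$$
(d-2\alpha)-(d+1)+2\alpha=-1 .
$$
So this ring is zero, and the claim follows.

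Near a point of $C^\circ$, take $f$ as one of the analytic coordinates on $\A^N$. Then $J$ is the sum of $(f)$ and the ideal ${\cal J}$ written in the other coordinates. Thresholds of ideals in disjoint sets of variables add, so ${\cal J}$ has threshold at least $\lambda-1$ on $C^\circ$. Therefore
$$
v({\cal J})\leqslant\frac{A}{\lambda-1}=\frac{3\alpha A}{d-5\alpha}.
$$
Combining this with (\ref{vJ}) and letting $c\to2$ proves Theorem 0.2. Q.E.D.

\section{Divisors of small discrepancy}

From now on $X$ is terminal, $d\geqslant40\alpha$, and $E$ is a maximal singularity of $\Sigma$. In Subsection 2.1 we attach a system of weights to $E$. In Subsection 2.2 we describe $E$ by means of the corresponding weighted blow up. Subsection 2.3 contains the numerical lemma.

\medskip
{\bf 2.1. The weights of a maximal singularity.} Theorem 0.2 gives $A-1<\eta\leqslant\frac{19}{35}A$, that is,
\begin{equation}\label{small}
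A<35/16 .
\end{equation}

Suppose that $\theta=0$. Then $v$ takes integer values and $A$ is an integer. As $E$ is exceptional and $X$ is terminal, $A=2$. So the centre of $v$ has codimension at most 2 in $C$. On the other hand $\eta>1$, and by (\ref{vJ}) the centre lies in the zero set of ${\cal J}$ when $c$ is close to 2. This contradicts (\ref{dim}). Hence $\theta>0$.

Put
$$
b_l=\lfloor\theta a_l\rfloor,\quad w_l=\theta a_l-b_l,\qquad b=\lfloor\theta d\rfloor,\quad w=\theta d-b,
$$
$$
\phi=b-\sum_lb_l,\qquad\tau=\sum_lw_l-w=\phi+\theta .
$$
Give $x_l$ the weight $w_l$. Every monomial of degree $d$ then has weight $w+j$ for some integer $j\geqslant0$. Accordingly we write
$$
f=f_0+f_1+f_2+\dots,
$$
where $f_j$ has weight $w+j$. Equivalently, $f_j$ has degree $b-j$ with respect to the weights $b_l$.

For a set of indices $I$, let $\A^I$ be the subspace where all coordinates with indices outside $I$ vanish. Put
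$$
\Pi=\{l\mid w_l=0\},\qquad L=\{x_l=0,\ l\in\Pi\}.
$$
Since $v(x_l)\geqslant w_l$, the centre of $v$ lies in $C^\theta=C\cap\A^\Pi$. In particular $C^\theta\neq\{0\}$.

Let $p\in C^\theta\setminus\{0\}$, and let $k$ be any index with $\partial_kf(p)\neq0$. Then $f$ contains the product of $x_k$ and a monomial in the variables indexed by $\Pi$. It follows that
\begin{equation}\label{k}
w_k=w,\qquad\partial_kf_0\in\C[x_l\mid l\in\Pi],\qquad\partial_kf_0(p)\neq0 .
\end{equation}
Thus $\tau$ is the age of $e^{2\pi i\theta}$ at $p$. Terminality gives $\tau>1$, so $\phi\geqslant1$.

\medskip
{\bf Lemma 2.1.} {\it The hypersurface $\{f_0=0\}$ is non-singular outside $L$. Either $f_0$ is irreducible, or one of the following holds:

{\rm(a)} $\Pi=\{i\}$ and $f_0=x_i^\nu f'$, where $\nu\geqslant1$ and $f'$ is irreducible and not divisible by $x_i$;

{\rm(b)} $\Pi$ has two elements, $w=0$, and $f_0$ is a polynomial without multiple factors in the two variables indexed by $\Pi$.}

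\medskip
{\bf Proof.} If $w=0$, then $f_0=f|_{\A^\Pi}$. By (\ref{k}) it is non-singular on $\A^\Pi\setminus\{0\}$. Since $C^\theta\neq\{0\}$, we have $|\Pi|\geqslant2$, and $f_0$ is irreducible if $|\Pi|\geqslant3$.

If $w>0$, then $\A^\Pi\subset C$. The polynomial $f_0$ is affine linear in the variables of weight $w$. By (\ref{k}), their coefficients are functions on $\A^\Pi$ with no common zero outside the origin. So $\{f_0=0\}\setminus L$ is a bundle of affine spaces over $\A^\Pi\setminus\{0\}$, hence non-singular and irreducible. A further component must lie in $L$, which is possible only for $|\Pi|=1$. Q.E.D.

\medskip
{\bf 2.2. The weighted blow up.} Introduce variables $u$ and $y_l=u^{b_l}x_l$, and put
$$
F=u^bf(x)=f_0(y)+uf_1(y)+u^2f_2(y)+\dots,\qquad Y=\{F=0\}\subset\A^{N+1}.
$$
Then $Y\setminus\{u=0\}\cong C\times\C^*$. The irreducible hypersurface $Y$ is bihomogeneous for the grading
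$$
\deg u=(0,1),\qquad\deg y_l=(a_l,b_l).
$$
We identify $\{u=0\}$ with $\A^N$. By Lemma 2.1, both $Y$ and its divisor $\{u=0\}$ are non-singular along $\{u=0\}\setminus L$.

Define a valuation $\tilde v$ of $R[u,u^{-1}]$ by
\begin{equation}\label{vt}
\tilde v(gu^j)=v(g)-k\theta+j\qquad(g\in R_k),
\end{equation}
taking the minimum over bihomogeneous components. This is a monomial extension of $\ord_E$ to $\C(X)(h,u)$. It takes integer values and $\tilde v(u)=1$, so it is the order along a prime divisor over $Y$. We have $\tilde v(y_l)=v(x_l)-w_l\geqslant0$, with equality for some $l\in\Pi$. So the centre of $\tilde v$ is a bihomogeneous subvariety of $\{u=0\}$ not contained in $L$.

The residue form of $Y$ is, up to sign, $u^{1-\phi}\,\Omega\wedge du/u$. By (\ref{A}), the log discrepancy of $\tilde v$ over $Y$ is therefore
$$
\tilde A=A-\theta+1-\phi=A-\tau+1 .
$$
It is a positive integer, and $\tau>1$. By (\ref{small}), $\tilde A\in\{1,2\}$. Over a non-singular variety, log discrepancy 1 corresponds to a prime divisor, and log discrepancy 2 to the blow up of a subvariety of codimension 2. We have proved the following.

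\medskip
{\bf Proposition 2.1.} {\it There is a component $D\not\subset L$ of $\{f_0=0\}=Y\cap\{u=0\}$ for which one of two possibilities holds:

{\rm(I)} $\tilde v=\ord_D$, $A=\tau$ and $\phi\in\{1,2\}$;

{\rm(II)} $\tilde v=\mult_B$ for a bihomogeneous prime divisor $B\subset D$, $B\not\subset L$. In this case $\phi=1$, $A=2+\theta$ and $\tau<19/16$.}

\medskip
Write $f_0=f'f''$, where $f'$ is the irreducible factor defining $D$, and $f''=1$ if $f_0$ is irreducible. By Lemma 2.1, $\{f'=f''=0\}\subset L$.

\medskip
{\bf Definition 2.1.} The component $D$ is {\it regular} if $f''=1$, or if the set $\{f'=f''=f_1=0\}$ has codimension 3 in $\A^N$.

\medskip
{\bf 2.3. A consequence of quasi-smoothness.} Put
$$
\delta=\frac{w+2}{41}<\frac3{41}.
$$

{\bf Lemma 2.2.} {\it Let $Z\subset\A^N$ be an irreducible subvariety containing the origin, and let $O$ be a set of indices. Assume that $\partial_lf_0$ and $\partial_lf_1$ vanish on $Z$ for all $l\notin O$. If $\operatorname{codim}Z+|O|\leqslant t$, then}
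$$
\tau\geqslant2-(t+1)\delta,\qquad\max_lw_l\leqslant\tau-2+(t+3)\delta .
$$

{\bf Proof.} Consider the new weights $r_l=w_l-40\delta a_l/d$. Since $40a_l\leqslant d$, we have $r_l\geqslant w_l-\delta\geqslant-\delta$. Put
$$
I=\{l\mid r_l\leqslant0\},\qquad I^+=\{l\mid r_l\geqslant\delta\}.
$$
Let $j\geqslant2$ and $l\notin I^+$. Every monomial of $\partial_lf_j$ has new weight
$$
w+j-40\delta-r_l\geqslant\delta-r_l>0,
$$
so it vanishes on $\A^I$. Hence $\partial_lf$ vanishes on $Z\cap\A^I$ for all $l\notin I^+\cup O$.

By quasi-smoothness, the remaining derivatives cut $Z\cap\A^I$ down to the origin. Therefore
$$
|I|-\operatorname{codim}Z\leqslant|I^+|+|O|,
$$
that is, $|I|\leqslant|I^+|+t$. For any index $j$ this gives
$$
\sum_lr_l\geqslant-\delta|I|+\delta|I^+|+\max(r_j-\delta,0)\geqslant-t\delta+\max(r_j-\delta,0).
$$
On the other hand, $\sum_lr_l\leqslant\tau+w-40\delta=\tau-2+\delta$. Both claims follow, since $w_j\leqslant r_j+\delta$. Q.E.D.

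\medskip
{\bf Corollary 2.1.} {\it If $D$ is not regular, then $\tau\geqslant2-5\delta$ and $\max w_l\leqslant\tau-2+7\delta$. In particular, $D$ is regular in case {\rm(II)}.}

\medskip
{\bf Proof.} In case (a) of Lemma 2.1, the restrictions of $f'$ and $f_1$ to $\{x_i=0\}$ have a common non-constant factor $q$. As $\deg q<d$, we can write $f_1|_{x_i=0}=qq'$, where $q'$ is zero or has positive degree. Take for $Z$ a component of $\{x_i=q=q'=0\}$, and put $O=\{i\}$.

In case (b), $f_1$ vanishes on $L$. Take $Z=L$ and $O=\Pi$.

In both cases Lemma 2.2 applies with $t=4$. The last claim holds because $2-15/41>19/16$. Q.E.D.

\section{Exclusion of maximal singularities}

We now complete the proof of Theorem 0.1. Case (I) is excluded in Subsection 3.1 when $D$ is regular, and in Subsection 3.2 when it is not. Case (II) is excluded in Subsection 3.3.

\medskip
{\bf 3.1. The hypertangent divisor.} Assume that $D$ is regular. On $C$ we have $f'f''=-f_1-f_2-\dots$, so $f'$ vanishes along $D$ to a higher order than its weight predicts. We adjoin the quotient $\rho=f'(y)/u$ and consider the bigraded ring
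$$
P=\C[u,y_1,\dots,y_N,\rho]\big/\bigl(u\rho-f',\ \rho f''+f_1+uf_2+\dots\bigr).
$$
It maps to $R[u,u^{-1}]$, and it agrees with ${\cal O}(Y)$ where $f''\neq0$. We have
$$
P/uP={\cal O}(D)[\rho]/(\rho f''+f_1).
$$
Either $f''=1$, or $f'',f_1$ is a regular sequence in the domain ${\cal O}(D)$. So $P/uP$ is a domain, birational to ${\cal O}(D)$. Consequently an element of $P$ vanishes along $D$ if and only if it lies in $uP$.

\medskip
{\bf Lemma 3.1.} {\it A general element $g\in\Sigma$ can be written as $g=u^{-\beta}G$, where $\beta\geqslant0$ and $G\in P\setminus uP$ has bidegree $(m,\beta)$.}

\medskip
{\bf Proof.} The function $u^{\lfloor\theta m\rfloor}g$ is a polynomial in $u$ and the $y_l$, of bidegree $(m,\lfloor\theta m\rfloor)$. Divide it by $u$ in $P$ as long as possible.

Among the generators of $P$, only $\rho$ can have negative second degree. If we reached a negative second degree, the resulting element would be divisible by $\rho$. Setting $u=1$ would then give $g\in f'R$. This is impossible for general $g$, since $\Sigma$ is mobile. Q.E.D.

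\medskip
In case (I), the lemma and (\ref{vt}) give $v(g)-\theta m=-\beta\leqslant0$. Thus $\eta\leqslant\theta\leqslant A-1$, a contradiction.

\medskip
{\bf 3.2. The non-regular case.} Assume that we are in case (I) and $D$ is not regular. Put
$$
\omega=\max_lw_l,\qquad\sigma=\max_l\frac{w_l}{a_l}\leqslant\theta .
$$
By (\ref{k}), $w\leqslant\omega$. So Corollary 2.1 gives $\omega\leqslant A-2+7(\omega+2)/41$, that is,
\begin{equation}\label{om}
\omega\leqslant\tfrac{41}{34}A-2 .
\end{equation}
Since $\eta>A-1$, it follows from (\ref{om}) and (\ref{small}) that
\begin{equation}\label{gap}
\eta-\omega>1-\tfrac7{34}A>\tfrac12 .
\end{equation}

{\bf Proposition 3.1.} {\it We have $\eta(\eta-\omega)\leqslant\frac{20}{19}\sigma A$.}

\medskip
{\bf Proof.} In both cases (a) and (b) of Lemma 2.1, $D\setminus L$ lies over a single orbit in $C^\theta$. Choose a point $p$ on this orbit and an index $i\in\Pi$ with $x_i(p)=1$. By Euler's identity there is $k\neq i$ with $\partial_kf(p)\neq0$. By (\ref{k}), $w_k=w$; in case (b) this means $\Pi=\{i,k\}$.

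The slice $U=C\cap\{x_i=1\}$ is non-singular at $p$. It has local coordinates $x_l$, $l\neq i,k$, whose weights $w_l$ are positive and have sum $A$. The functions $u$ and $y_l$, $l\neq k$, are local coordinates on $Y$ at a general point of $D$. Hence, for homogeneous $g$, the number $v(g)$ is the weighted order of $g|_U$ at $p$.

Choose $j\neq i,k$ for which $w_j/a_j$ is minimal. Then
\begin{equation}\label{j}
\frac{dw_j}{a_j}\leqslant\frac{dA}{d-2\alpha}\leqslant\frac{20}{19}A .
\end{equation}
Let $r$ be the denominator of $\theta$. For general constants $c_l$, map the germ $(\C^2,0)$ with coordinates $(s,x_j)$ to $(U,p)$ by
\begin{equation}\label{sub}
x_l=c_ls^{rw_l}\qquad(l\neq i,j,k).
\end{equation}
Let $\gamma_1,\gamma_2$ be the pull backs of two general elements $g_1,g_2\in\Sigma$. Write $\gamma_1=s^\mu\gamma_1'$, where $\gamma_1'$ is not divisible by $s$.

Apply Proposition 1.1 to the cone over the $x_j$-axis of $U$. It shows that $g_1$ has multiplicity at most $m$ along this axis, so $\mu\leqslant r\omega m$. Give $s$ and $x_j$ the weights $1/r$ and $w_j$. Then $\gamma'_1$ has order at least $(\eta-\omega)m>0$, and $\gamma_2$ has order at least $\eta m$.

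The set $\{g_1=g_2=0\}$ has codimension 2 in $U$. For $s\neq0$, the maps (\ref{sub}) with varying $c_l$ form a smooth morphism to $U$. So for general $c_l$ the germs $\gamma_1'$ and $\gamma_2$ have no common factor, and
\begin{equation}\label{low}
(\gamma_1'\cdot\gamma_2)_0\geqslant\frac{r\,\eta(\eta-\omega)m^2}{w_j}.
\end{equation}

The left hand side of (\ref{low}) counts, with multiplicities, the solutions of $\gamma'_1=0$, $\gamma_2=\varepsilon$ near the origin for small $\varepsilon\neq0$. All of them have $s\neq0$. They are therefore isolated solutions, with the same multiplicities, of the system
$$
f=g_1=g_2-\varepsilon=0
$$
in the variables $s,x_j,x_k$, obtained by substituting $x_i=1$ and (\ref{sub}).

Give these three variables the degrees $1/(r\sigma)$, $a_j$, $a_k$. Since $w_l/\sigma\leqslant a_l$, the three equations have degrees at most $d,m,m$. By the weighted B\'ezout theorem they have at most $r\sigma dm^2/(a_ja_k)$ isolated solutions. Comparing this with (\ref{low}) and using (\ref{j}) proves the proposition. Q.E.D.

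\medskip
Together with (\ref{gap}), the proposition gives
\begin{equation}\label{fin}
(A-1)\left(1-\tfrac7{34}A\right)<\tfrac{20}{19}\,\sigma A .
\end{equation}

Suppose that $\phi=2$. Then $2<A<35/16$ and $\sigma\leqslant\theta<3/16$. The left hand side of (\ref{fin}) exceeds $1/2$. The right hand side is less than $\frac{20}{19}\cdot\frac3{16}\cdot\frac{35}{16}<\frac12$, a contradiction.

Suppose that $\phi=1$. Then $A=1+\theta<2$, and (\ref{om}) gives $A\geqslant68/41$ and $\omega<7/17$. In particular $\theta\geqslant27/41>\omega$. A variable with $a_l=1$ would have $w_l=\theta$, so all $a_l\geqslant2$ and $\sigma<7/34$. Dividing (\ref{fin}) by $A$, we obtain
$$
\frac{27}{68}\cdot\frac{10}{17}<\frac{20}{19}\cdot\frac7{34}.
$$
This is false: the left hand side exceeds $0.23$ and the right hand side is less than $0.22$. Case (I) is excluded.

\medskip
{\bf 3.3. The centre of codimension two.} In case (II) we have $A-1=1+\theta$. By (\ref{vt}), it is enough to prove that
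\begin{equation}\label{goal}
\tilde v(g)\leqslant m
\end{equation}
for general $g\in\Sigma$. Note that $\dim B=N-2$. There are two possibilities.

\medskip
{\it Assume first that $B\cap\Sing Y$ has codimension at least 2 in $B$.} Use the total grading $\deg u=1$, $\deg y_l=a_l+b_l$. Cut $B$ by $N-4$ general homogeneous polynomials of sufficiently divisible degree. We obtain a homogeneous surface $T\subset B$ that meets $\Sing Y$ at most in the origin.

For $\beta=\lfloor\theta m\rfloor$, the polynomial $G=u^\beta g$ has total degree $m+\beta$. By Proposition 1.1,
$$
\beta+\tilde v(g)=\mult_BG\leqslant\mult_TG\leqslant m+\beta,
$$
and (\ref{goal}) follows.

\medskip
{\it Assume now that $B\cap\Sing Y$ has a component $W$ of dimension $N-3$.} Then $W\subset L$, and $f_1$ and all the derivatives $\partial_lf_0$ vanish on $W$. Choose $i\in\Pi$ such that $y_i$ does not vanish identically on $B$. Let $\bar f_1$ be the restriction of $f_1$ to the hyperplane $\{y_i=0\}\subset\A^N$.

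\medskip
{\bf Lemma 3.2.} {\it The critical locus of $\bar f_1$ has codimension at least 5 in the hyperplane $\{y_i=0\}$.}

\medskip
{\bf Proof.} Otherwise its intersection with $W$ has a homogeneous component $Z$ of codimension at most 7 in $\A^N$. Lemma 2.2 with $O=\{i\}$ and $t=8$ gives $\tau\geqslant2-27/41>19/16$. This contradicts Proposition 2.1. Q.E.D.

\medskip
By Grothendieck's theorem \cite{CL}, the hypersurface $\{y_i=\bar f_1=0\}$ is factorial. So its prime divisor $W$ is cut out by one homogeneous element of positive degree.

We now compare degrees for the grading by the weights $a_l$. For a homogeneous variety $V$, put
$$
e(V)=\lim_{z\to1}\,(1-z)^{\dim V}\sum_k\dim{\cal O}(V)_k\,z^k,
$$
and let $e_0=d/(a_1\cdots a_N)$. The hypersurface $\{y_i=\bar f_1=0\}$ has $e=a_ie_0$, so $e(W)\geqslant a_ie_0$. As $W$ is a component of $B\cap\{y_i=0\}$, we also have $e(W)\leqslant a_ie(B)$. Hence $e(B)\geqslant e_0$.

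By Corollary 2.1, $D$ is regular, so Subsection 3.1 applies. The complete intersection $D'=\operatorname{Spec}P/uP$ has $e(D')=e_0$. Since $B\not\subset L$, the map $D'\to D$ is an isomorphism at the generic point of $B$. Let $B'\subset D'$ be the corresponding prime divisor. From ${\cal O}(B)\subset{\cal O}(B')$ we get $e(B')\geqslant e_0$.

Write $g=u^{-\beta}G$ as in Lemma 3.1. The restriction of $G$ to $D'$ is non-zero and has degree $m$. Therefore
$$
\ord_{B'}(G|_{D'})\cdot e(B')\leqslant m\,e_0,
$$
and so
$$
\tilde v(g)=\mult_BG-\beta\leqslant\ord_{B'}(G|_{D'})\leqslant m .
$$
This proves (\ref{goal}) and excludes case (II).

Thus $\Sigma$ has no maximal singularity, and Theorem 0.1 is proved. Q.E.D.

\end{document}
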